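# Stratification for cochains on every space with Noetherian mod $p$ cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benson, Iyengar and Krause classified the localising subcategories of the derived category of $C^*(BG;k)$ for a finite group $G$. We classify the localising and colocalising subcategories for $C^*(X;k)$, where $X$ is any space and $k$ is any commutative ring of positive characteristic such that $H^*(X;k)$ is Noetherian. This answers a question of Barthel, Castellana, Heard and Valenzuela. We also prove that, if $H^*(X;\mathbb F_p)$ is Noetherian, then $C^*(X;\mathbb F_p)$ is finitely built from cochains on elementary abelian $p$-groups.

## 1. Introduction

Let $R$ be a commutative ring spectrum. Write $\mathsf D(R)$ for its derived category, and $H^*M=\pi_{-*}M$ for an $R$-module $M$. Call $R$ *Noetherian* if $H^*R$ is Noetherian, and write $\operatorname{Spec}H^*R$ for the set of homogeneous primes.

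If $\mathsf D(R)$ is *stratified* by $H^*R$, then support gives a bijection between its localising subcategories and the subsets of $\operatorname{Spec}H^*R$ [BIK2]. If it is *costratified*, then cosupport does the same for colocalising subcategories [BIK4]. The definitions are recalled in §2.

### Previous results

Benson, Iyengar and Krause [BIK3, Theorem 1.1] proved that $\mathsf D(C^*(BG;k))$ is stratified when $G$ is a finite group and $k$ is a field of characteristic $p$. Stratification of mod $p$ cochains has also been established for:

* certain spaces built from spherical fibrations, by Shamir [Sh];
* classifying spaces of compact Lie groups, connected $p$-compact groups and $p$-local finite groups, by Benson–Greenlees [BG] and Barthel–Castellana–Heard–Valenzuela [BCHV1];
* classifying spaces of a class of topological groups including Kac–Moody groups, and connected $H$-spaces with Noetherian cohomology [BCHV2];
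* classifying spaces of all $p$-local compact groups and of locally finite Artinian groups, by Castellana–Gómez [CG].

The last paper also treats groups with a finite classifying space for proper actions, over any Noetherian coefficient ring.

The guiding question of [BCHV2] is: *for which spaces $X$ with Noetherian mod $p$ cohomology is $\mathsf D(C^*(X;\mathbb F_p))$ stratified?* For connected $p$-good $X$, that paper shows that stratification is equivalent to *Chouinard's condition*: induction and coinduction to elementary abelian groups detect zero modules. By [BCHS] it is also equivalent to costratification. Whether these conditions always hold was left open.

### New results

**Theorem A.** *Let $X$ be a space and $k$ a commutative ring such that $H^*(X;k)$ is Noetherian. Then $\mathsf D(C^*(X;k))$ is stratified and costratified by $H^*(X;k)$ in each of the following cases.*

1. *The ring $k$ has positive characteristic. No further condition on $X$ is needed.*
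2. *The ring $k$ is arbitrary, each $H_n(X;\mathbb Z)$ is finitely generated, and $X$ is rationally formal or has finite-dimensional rational cohomology.*

*More generally, the conclusion holds whenever it holds for the ring spectrum $C^*(X;k)\otimes\mathbb Q$.*

So the answer to the question is "all of them". Given finite generation of the relevant cohomology rings, Theorem A contains all the stratification results listed above.

By [BIK2, §§6–7], in the situation of Theorem A the thick subcategories of compact modules correspond to the specialisation closed subsets of $\operatorname{Spec}H^*(X;k)$. The telescope conjecture holds, and $\operatorname{supp}(M\otimes N)=\operatorname{supp}M\cap\operatorname{supp}N$ for all modules $M,N$. We do not settle the case of arbitrary spaces in characteristic zero.

The second theorem is a finite form of Chouinard's condition. Let $V$ be an elementary abelian $p$-group. Every map of unstable algebras $H^*(X;\mathbb F_p)\to H^*(BV;\mathbb F_p)$ is realised by a map from $BV$ to the $p$-profinite completion of $X$. It therefore makes $C^*(BV;\mathbb F_p)$ a $C^*(X;\mathbb F_p)$-algebra.

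**Theorem B.** *Let $X$ be connected with Noetherian mod $p$ cohomology. Then $C^*(X;\mathbb F_p)$ lies in the thick subcategory generated by the modules $C^*(BV;\mathbb F_p)$ attached to the finite maps of unstable algebras $H^*(X;\mathbb F_p)\to H^*(BV;\mathbb F_p)$.*

There are finitely many such maps up to isomorphism. Thus $C^*(X;\mathbb F_p)\to\prod C^*(BV;\mathbb F_p)$ admits descent in the sense of [Ma], and Chouinard's condition always holds. For classifying spaces of finite groups, Theorem B follows from a theorem of Carlson [Ca].

Theorem B, and Theorem A over fields of characteristic $p$, are proved for $p$-profinite spaces. They therefore also apply to continuous cochains on any profinite group with Noetherian mod $p$ cohomology.

### Method

A general space comes with no transfer and no unitary embedding. In their place we use the map
$$BV\times\operatorname{Map}(BV,X)_\varphi\longrightarrow BV\times X,\qquad (b,f)\longmapsto (b,f(b)).$$
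Algebraic Smith theory shows that, once an Euler class is inverted, this map identifies infinitesimal neighbourhoods of the graph of $\varphi$ with those of a constant section (§4). Near a constant section, Koszul objects are finitely built from $C^*(BV)$. This reduces Theorem A, one prime at a time, to the known case of elementary abelian groups (§§5–6). Theorem B requires a further induction over mapping spaces (§7).

## 2. Modules over ring spectra

Cohomology rings are graded commutative, and all elements, ideals and modules are homogeneous. We use the graded forms of Nakayama's lemma, the Artin–Rees lemma and Krull's intersection theorem. Tensor products of module spectra are derived. If $H^*N$ is flat over $H^*R$, then
$$H^*(M\otimes_RN)\cong H^*M\otimes_{H^*R}H^*N.$$

Let $R$ be Noetherian. For a finite sequence $x$ of even-degree elements of $H^*R$, let $M/\!\!/x$ be the tensor product of $M$ with the cones of the $x_i$. It lies in $\operatorname{Thick}(M)$. We use two standard facts.

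**(K1)** Elements of the ideal $(x)$ act nilpotently on $M/\!\!/x$. If each $x_i$ acts nilpotently on $M$, then $M\in\operatorname{Thick}(M/\!\!/x)$.

**(K2)** If $M$ is compact and a power of each $x_i$ kills $H^*M$, then each $x_i$ acts nilpotently on $M$. Hence $M\in\operatorname{Thick}(R/\!\!/x)$.

For a prime $\mathfrak p$, choose $x$ with $\sqrt{(x)}=\mathfrak p$ and put $K_R(\mathfrak p)=R_{\mathfrak p}/\!\!/x$. Its cohomology has finite length over $H^*R_{\mathfrak p}$. By (K2), every compact $R_{\mathfrak p}$-module with finite length cohomology lies in $\operatorname{Thick}(K_R(\mathfrak p))$.

We recall some facts from [BIK1, BIK2, BIK4]; see also [BCHV1, §2]. There are idempotent functors
$$\Gamma_{\mathfrak p}=\Gamma_{\mathfrak p}R\otimes_R-,\qquad \Lambda^{\mathfrak p}=\operatorname{Hom}_R(\Gamma_{\mathfrak p}R,-).$$
The subcategory $\Gamma_{\mathfrak p}\mathsf D(R)$ consists of the modules with $\mathfrak p$-local, $\mathfrak p$-torsion cohomology. It is nonzero and equals $\operatorname{Loc}(\Gamma_{\mathfrak p}R)=\operatorname{Loc}(K_R(\mathfrak p))$. For distinct primes, $\Gamma_{\mathfrak p}\Gamma_{\mathfrak p'}=0$.

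The local-to-global principles always hold in $\mathsf D(R)$. Consequently, $\mathsf D(R)$ is stratified exactly when every $\Gamma_{\mathfrak p}\mathsf D(R)$ is a minimal localising subcategory. It is costratified exactly when every $\Lambda^{\mathfrak p}\mathsf D(R)$ is a minimal colocalising subcategory.

Say that $R$ is *minimal at $\mathfrak p$* if both conditions hold at $\mathfrak p$. This depends only on $R_{\mathfrak p}$. The next lemma is a one-prime version of the descent arguments in [BIK4, BCHV1].

**Lemma 2.1.** *Let $R\to S$ be a map of Noetherian commutative ring spectra, and let $\mathfrak q\in\operatorname{Spec}H^*S$ lie over $\mathfrak p$. Suppose that $\Gamma_{\mathfrak p}R\in\operatorname{Loc}_R(\Gamma_{\mathfrak q}S)$. If $S$ is minimal at $\mathfrak q$, then $R$ is minimal at $\mathfrak p$.*

*Proof.* Let $0\ne M\in\Gamma_{\mathfrak p}\mathsf D(R)$, and put $N=\Gamma_{\mathfrak q}S\otimes_RM\in\Gamma_{\mathfrak q}\mathsf D(S)$. The hypothesis gives $M\in\operatorname{Loc}_R(N)$, so $N\neq0$. Minimality at $\mathfrak q$ and restriction of scalars give
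$$\Gamma_{\mathfrak q}S\in\operatorname{Loc}_R(N)\subseteq\operatorname{Loc}_R(M).$$
Hence $\operatorname{Loc}_R(M)$ contains $\Gamma_{\mathfrak p}R$, and so equals $\Gamma_{\mathfrak p}\mathsf D(R)$.

The functor $F=\operatorname{Hom}_R(\Gamma_{\mathfrak q}S,-)$ takes values in $\Lambda^{\mathfrak q}\mathsf D(S)$. The hypothesis gives $M\in\operatorname{Coloc}_R(FM)$ for every $M\in\Lambda^{\mathfrak p}\mathsf D(R)$. If $M\ne0$, then $FM\ne0$, so $FM$ cogenerates $\Lambda^{\mathfrak q}\mathsf D(S)$. For any $M'\in\Lambda^{\mathfrak p}\mathsf D(R)$ we obtain
$$M'\in\operatorname{Coloc}_R(FM')\subseteq\operatorname{Coloc}_R(FM)\subseteq\operatorname{Coloc}_R(M).\qquad\square$$

**Lemma 2.2.** *Let $R$ be an augmented algebra over a field $\kappa$, with $H^{<0}R=0$ and $H^0R=\kappa$.*

(a) *Every module with finite-dimensional total cohomology lies in $\operatorname{Thick}_R(\kappa)$.*

(b) *Suppose that $H^iM=0$ for $i\ll0$, that $H^iN=0$ for $i\gg0$, and that each $H^iN$ is finite-dimensional. Then every map $M\to N$ factors through an object of $\operatorname{Thick}_R(\kappa)$.*

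*Proof.* Model $R$ by an associative dg algebra. Replace it by the quasi-isomorphic subalgebra $\kappa\oplus U\oplus R^{\ge2}$, where $U$ is a complement to the boundaries in $R^1$.

For a dg module $N$ and an integer $a$, choose a complement $U'$ to the boundaries in $N^a$. Then $N\langle a\rangle=U'\oplus N^{>a}$ is a dg submodule with cohomology $H^{\ge a}N$.

(a) Let $a$ be the lowest degree in which $N$ has cohomology. Then $N\simeq N\langle a\rangle$. Projecting $U'$ onto its subspace of cocycles gives a module map from $N\langle a\rangle$ to a finite sum of shifts of $\kappa$, and this map is bijective on $H^a$. Its fibre has cohomology of smaller dimension, so induction applies. The argument also shows that all augmentations give the same module $\kappa$.

(b) Choose $a$ with $M\simeq M\langle a\rangle$. The augmentation ideal of $R$ lies in degrees $\geq 1$, so the normalised bar resolution of $M\langle a\rangle$ lies in degrees $\ge a$. Any chain map from this resolution to $N$ lands in $N\langle a-1\rangle$. Now apply (a). $\square$

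**Lemma 2.3.** *Let $R$ be a Noetherian commutative $\mathbb F_p$-algebra spectrum, let $V$ be an elementary abelian $p$-group, and put $A=C^*(BV;\mathbb F_p)\otimes_{\mathbb F_p}R$. Let $I\subseteq H^*A$ be an ideal such that $H^*A/I$ is finite over $H^*R$. Then $I$ contains a regular sequence $y$ of even-degree elements such that $H^*(A/\!\!/y)=H^*A/(y)$ is finite free over $H^*R$.*

*Proof.* The ring $H^*(BV;\mathbb F_p)$ is finite free over a polynomial ring on classes $t_1,\dots,t_r$ of degree two. Modulo $I$, the powers of $t_i$ span a finitely generated $H^*R$-module. So $I$ contains a homogeneous monic polynomial $y_i\in H^*R[t_i]$ of positive degree in $t_i$. These polynomials have the required properties. $\square$

## 3. Input from Lannes theory

Fix a prime $p$. Unspecified coefficients are $\mathbb F_p$, and $C,E,V,W$ denote elementary abelian $p$-groups. Put
$$H_V=H^*(BV),\qquad e_V=\prod_{0\ne u\in H^1(BV)}\beta u,$$
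where $\beta$ is the Bockstein. For $V=0$ we have $e_V=1$.

A space is *$p$-finite* if it has finitely many components, each with finitely many nonzero homotopy groups, all finite $p$-groups. A *$p$-profinite space* is a pro-object $X=\{X_\alpha\}$ in the $\infty$-category of $p$-finite spaces. For a field $\kappa$ of characteristic $p$, set
$$C^*X=\operatorname{colim}_\alpha C^*X_\alpha,\qquad C^*(X;\kappa)=C^*X\otimes_{\mathbb F_p}\kappa,\qquad X^{BV}=\{\operatorname{Map}(BV,X_\alpha)\}.$$
The functor $C^*$ takes finite products to tensor products. Every space has a $p$-profinite completion with the same $\mathbb F_p$-cochains. A map $Z\to X$ is called *finite* if $H^*Z$ is a finitely generated $H^*X$-module.

Lannes' functor $T_V$ is left adjoint to $H_V\otimes-$ on unstable modules. It is exact and preserves tensor products [La]. We use the following published results; [Hea, §2] is a convenient summary of (L2)–(L4).

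**(L1)** [La, Mo] For every $p$-profinite space $X$, evaluation induces an isomorphism $T_VH^*X\cong H^*(X^{BV})$. Homotopy classes of maps $BV\to X$ correspond bijectively to maps of unstable algebras $H^*X\to H_V$.

For the rest of this section, $X$ is a connected $p$-profinite space with Noetherian cohomology. Then $X^{BV}$ has finitely many components $X_\varphi$, indexed by the classes of maps $\varphi\colon BV\to X$.

For $Z\to X$, let $Z_\varphi$ be the preimage of $X_\varphi$ in $Z^{BV}$. Evaluation at the base point gives $\rho\colon Z_\varphi\to Z$. We regard $Z_\varphi$ as a space over $X$ through $\rho$.

**(L2)** [DW2, Proposition 4.8] For each $\psi\colon BW\to X$ there is a subgroup $\ker\psi\le W$ such that $\psi$ factors through a finite map $B(W/\ker\psi)\to X$.

Write $\operatorname{rk}\psi$ for the rank of $W/\ker\psi$. This is the Krull dimension of the image of $\psi^*$. It is therefore at most $\dim H^*X$, and it cannot increase on restriction to a subgroup.

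**(L3)** [Re, BZ] Up to isomorphism there are finitely many pairs $(V,\varphi)$ with $\varphi\colon BV\to X$ finite. The kernel of $H^*X\to\prod_{(V,\varphi)}H_V$ is nilpotent.

**(L4)** [DW1], [Hen, Corollary 1.12] If $\varphi\colon BV\to X$ and $Z\to X$ are finite, then $Z_\varphi\to X$ is finite. In particular, $H^*X_\varphi$ is Noetherian.

Finally, let $\operatorname{Fix}$ be the left adjoint of the functor $H_V\otimes-$ from unstable modules to unstable modules with a compatible $H_V$-action. By adjunction, $\operatorname{Fix}(H_V\otimes M)=T_VM$.

**(L5)** [La, §4], [DW1], [LZ] The functor $\operatorname{Fix}$ is exact, and the natural map
$$\operatorname{Fix}(N\otimes_{H_V}N')\to\operatorname{Fix}N\otimes\operatorname{Fix}N'$$
is an isomorphism. If $N$ is finitely generated over $H_V$, then the unit $N\to H_V\otimes\operatorname{Fix}N$ becomes an isomorphism after inverting $e_V$.

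**Lemma 3.1.** *Let $\kappa$ be a field of characteristic $p$. Every prime $\mathfrak p$ of $H^*(X;\kappa)$ has the form $(\varphi^*)^{-1}\mathfrak q$, where $\varphi\colon BV\to X$ is finite and $\mathfrak q$ is a prime of $H^*(BV;\kappa)$ not containing $e_V$.*

*Proof.* After tensoring with $\kappa$, the map in (L3) is still finite with nilpotent kernel. By lying over, $\mathfrak p=(\varphi^*)^{-1}\mathfrak q$ for some finite $\varphi$ and some prime $\mathfrak q$. Choose these with $V$ of least rank.

Suppose $e_V\in\mathfrak q$. Then $\beta u\in\mathfrak q$ for some $u\ne0$. Also $u\in\mathfrak q$, since $u^2$ is $0$ or $\beta u$. So $\mathfrak q$ contains the kernel of the surjective restriction map to the proper subgroup $\ker u$. This contradicts the choice of $V$. $\square$

## 4. The local structure of the evaluation map

Let $X$ be a connected $p$-profinite space with Noetherian cohomology. Let $\kappa$ be a field of characteristic $p$, and let $\varphi\colon BV\to X$ be finite. Put
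$$R=C^*(X;\kappa),\quad S=C^*(BV;\kappa),\quad T=C^*(X_\varphi;\kappa),\quad A=S\otimes_\kappa R,\quad B=S\otimes_\kappa T.$$
All five are Noetherian. The maps
$$BV\xrightarrow{\ b\mapsto(b,\varphi)\ }BV\times X_\varphi\xrightarrow{\ (\mathrm{pr}_1,\mathrm{ev})\ }BV\times X\xrightarrow{\ \mathrm{pr}_2\ }X$$
induce maps of commutative ring spectra
$$R\longrightarrow A\xrightarrow{\ \theta\ }B\xrightarrow{\ \varepsilon\ }S,\tag{4.1}$$
whose composite is $\varphi^*$.

Fix a prime $\mathfrak q$ of $H^*S$ with $e_V\notin\mathfrak q$. Let $\mathfrak b,\mathfrak a,\mathfrak p$ be its preimages in $H^*B,H^*A,H^*R$, respectively. Put
$$\mathcal A=H^*A_{\mathfrak a},\qquad \mathcal B=H^*B_{\mathfrak b},\qquad I=\ker(H^*A\to H^*S).$$

The idea of studying $T_V$ by completing along $I$ and then localising is due to Dwyer and Wilkerson [DW1]. We need it in the following form.

**Proposition 4.1.**

(a) *For every $\mathcal A$-module $N$ killed by a power of $I$, the map $N\to N\otimes_{\mathcal A}\mathcal B$ is bijective.*

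(b) *The ring $\mathcal B$ is flat over $\mathcal A$, and faithfully flat over $H^*R_{\mathfrak p}$.*

(c) *For every finite map $Z\to X$, evaluation $BV\times Z_\varphi\to Z$ induces an equivalence*
$$C^*(Z;\kappa)\otimes_RB_{\mathfrak b}\xrightarrow{\ \sim\ }C^*(BV\times Z_\varphi;\kappa)_{\mathfrak b},$$
*natural in $Z$.*

*Proof.* Let $\mathfrak n=H^{>0}T$ and $J=H^*S\otimes_\kappa\mathfrak n=\ker(H^*B\to H^*S)$. Then $\theta(I)\subseteq J$. For $Z\to X$ finite, put
$$M=H^*(BV\times Z;\kappa),\qquad M'=H^*(BV\times Z_\varphi;\kappa).$$
We first show that $(\mathrm{pr}_1,\mathrm{ev})^*$ induces isomorphisms
$$(M/I^nM)[e_V^{-1}]\xrightarrow{\ \sim\ }(M'/J^nM')[e_V^{-1}]\qquad(n\ge1).\tag{4.2}$$
It suffices to do this for $\kappa=\mathbb F_p$.

The map $H_V\otimes H^*X\to H_V$ with kernel $I$ is a map of unstable $H_V$-modules. Applying $\operatorname{Fix}$ to it gives the augmentation $H^*(X^{BV})\to\mathbb F_p$ at the point $\varphi$. By exactness, $\operatorname{Fix}I$ is the kernel $\tilde{\mathfrak n}$ of this augmentation.

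Apply $\operatorname{Fix}$ to the exact sequence given by multiplication,
$$I^{\otimes_{H_V}n}\otimes_{H_V}M\longrightarrow M\longrightarrow M/I^nM\longrightarrow0.$$
By (L1) and (L5),
$$\operatorname{Fix}(M/I^nM)=H^*(Z^{BV})/\tilde{\mathfrak n}^nH^*(Z^{BV})=H^*Z_\varphi/\mathfrak n^nH^*Z_\varphi.$$
The second equality holds because the idempotents of the other components of $X^{BV}$ lie in every power of $\tilde{\mathfrak n}$.

The unit $M\to H_V\otimes\operatorname{Fix}M$ is $(\mathrm{pr}_1,\mathrm{ev})^*$. By naturality, the unit for $M/I^nM$ is the induced map $M/I^nM\to M'/J^nM'$. Moreover, $M/I^nM$ is finitely generated over $H_V$, because $M$ is finite over the Noetherian ring $H^*A$ and $H^*A/I=H_V$. So (L5) gives (4.2).

Return to general $\kappa$, and localise (4.2) at $\mathfrak q$. Modulo $I^n$ this is localisation at $\mathfrak a$, and modulo $J^n$ it is localisation at $\mathfrak b$. Taking $Z=X$ gives $\mathcal A/I^n\mathcal A\cong\mathcal B/J^n\mathcal B$.

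The cases $n=1,2$ show that $J\mathcal B=I\mathcal B+J^2\mathcal B$. Hence $J\mathcal B=I\mathcal B$ by Nakayama's lemma. We obtain
$$\mathcal A/I^n\mathcal A\cong\mathcal B/I^n\mathcal B,\qquad M_{\mathfrak a}/I^nM_{\mathfrak a}\cong M'_{\mathfrak b}/I^nM'_{\mathfrak b}.\tag{4.3}$$
The first isomorphism proves (a).

For (b), let $\mathfrak c\subseteq\mathcal A$ be an ideal, and let $z$ lie in the kernel of $\mathfrak c\otimes_{\mathcal A}\mathcal B\to\mathcal B$. By (a), the injection $\mathfrak c/(\mathfrak c\cap I^n\mathcal A)\to\mathcal A/I^n\mathcal A$ stays injective after tensoring with $\mathcal B$. So $z$ comes from $(\mathfrak c\cap I^n\mathcal A)\otimes_{\mathcal A}\mathcal B$ for every $n$. The Artin–Rees lemma and Krull's theorem give
$$z\in\bigcap_m I^m(\mathfrak c\otimes_{\mathcal A}\mathcal B)=0.$$
Thus $\mathcal B$ is flat over $\mathcal A$. Since $H^*A$ is free over $H^*R$, the local homomorphism $H^*R_{\mathfrak p}\to\mathcal B$ is flat, and hence faithfully flat.

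By (b), the map in (c) induces $M_{\mathfrak a}\otimes_{\mathcal A}\mathcal B\to M'_{\mathfrak b}$ on cohomology. Both sides are finitely generated $\mathcal B$-modules, by (L4). By (4.3), the map is bijective modulo every power of $I$. It is therefore surjective by Nakayama's lemma and injective by Krull's theorem. $\square$

## 5. Stratification over fields of characteristic $p$

**Theorem 5.1.** *In the situation of §4, we have $K_R(\mathfrak p)\in\operatorname{Thick}_R(K_S(\mathfrak q))$.*

*Proof.* Write $K=K_R(\mathfrak p)=R_{\mathfrak p}/\!\!/x$. We follow the three maps in (4.1).

*From $R$ to $A$.* The quotient $H^*A/I=H^*S$ is finite over $H^*R$. Choose $y$ in $I$ as in Lemma 2.3, and put $P=A_{\mathfrak a}/\!\!/y$. Then $H^*P$ is a localisation of the free $H^*R$-module $H^*A/(y)$, so it is flat over $H^*R_{\mathfrak p}$. Also $H^*P/\mathfrak pH^*P\ne0$, since $y$ and $\mathfrak p$ lie in $\mathfrak a$.

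Lift a basis of $H^*P/\mathfrak pH^*P$ over the graded residue field of $\mathfrak p$. This gives a map $P_0\to P$, where $P_0$ is a nonzero sum of shifts of $R_{\mathfrak p}$. By flatness and induction on length, $H^*P_0\to H^*P$ becomes bijective after tensoring with any $H^*R_{\mathfrak p}$-module of finite length. Hence $K\otimes_RP_0\simeq K\otimes_RP$. So a shift of $K$ is an $R$-module retract of
$$L:=K\otimes_RP=A_{\mathfrak a}/\!\!/(x,y).$$

The ring $(H^*A/(\mathfrak p,y))_{\mathfrak p}$ is finite over a graded field, so it is Artinian. Thus $L$ is a compact $A_{\mathfrak a}$-module with finite length cohomology.

*From $A$ to $B$.* A power of $I$ kills $H^*L$. By Proposition 4.1(a) and (b), the map
$$L\longrightarrow L':=L\otimes_{A_{\mathfrak a}}B_{\mathfrak b}$$
is an equivalence of $A$-modules. In particular, $L'$ is a compact $B_{\mathfrak b}$-module with finite length cohomology.

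*From $B$ to $S$.* Choose a sequence $z$ of even-degree elements of $H^*T$ with $\sqrt{(z)}=H^{>0}T$. These elements lie in $\mathfrak b$, so they act nilpotently on $L'$ by (K2). The module $T/\!\!/z$ has finite-dimensional cohomology, so it lies in $\operatorname{Thick}_T(\kappa)$ by Lemma 2.2(a). Therefore
$$L'\in\operatorname{Thick}_B(L'\otimes_TT/\!\!/z)\subseteq\operatorname{Thick}_B(L'\otimes_T\kappa).$$

Now $L'\otimes_T\kappa\simeq L'\otimes_{B_{\mathfrak b}}S_{\mathfrak q}$ is a compact $S_{\mathfrak q}$-module on which every element of $\mathfrak q$ acts nilpotently. So it lies in $\operatorname{Thick}_S(K_S(\mathfrak q))$. Restricting scalars along (4.1) finishes the proof. $\square$

**Corollary 5.2.** *Let $X$ be a $p$-profinite space with Noetherian cohomology, and let $\kappa$ be a field of characteristic $p$. Then $\mathsf D(C^*(X;\kappa))$ is stratified and costratified by $H^*(X;\kappa)$.*

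*Proof.* There are finitely many components, so we may assume that $X$ is connected. Given $\mathfrak p$, choose $\varphi$ and $\mathfrak q$ by Lemma 3.1. Theorem 5.1 gives $\Gamma_{\mathfrak p}R\in\operatorname{Loc}_R(\Gamma_{\mathfrak q}S)$.

By [BK], $\mathsf D(S)$ is equivalent to $\mathsf K(\operatorname{Inj}\kappa V)$. It is stratified [BIK3, Theorem 1.1] and costratified [BIK4, §11]. Lemma 2.1 shows that $R$ is minimal at $\mathfrak p$. $\square$

## 6. General coefficients

**Proposition 6.1.** *Let $X$ be a space and $k$ a commutative ring such that $R=C^*(X;k)$ is Noetherian. Then $R$ is minimal at every prime $\mathfrak p$ that contains a prime number $p$.*

*Proof.* Since $H^0R=k^{\pi_0X}$ is Noetherian, $X$ has finitely many components. We may assume it is connected. Then $k$ is Noetherian and each $H^nR$ is a finitely generated $k$-module. Let $\mathfrak r=\mathfrak p\cap k$, and let $\kappa$ be the residue field of $\mathfrak r$. Put
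$$\bar k=k\otimes^{\mathbf L}_{\mathbb Z}\mathbb F_p,\qquad \bar R=R\otimes_{\mathbb Z}\mathbb F_p\simeq C^*(X;\bar k),\qquad R'=R\otimes_k\kappa.$$

*Step 1: $R'$ is Noetherian and minimal at every prime.* The module $\bar R$ is the cone of $p$ on $R$, so $H^*\bar R$ is finite over $H^*R$. The finitely generated $k$-module $H^n\bar R$ has $\operatorname{Hom}_{\mathbb F_p}(H_n(X;\mathbb F_p),k/p)$ as a summand. Since $k/p\ne0$, each $H_n(X;\mathbb F_p)$ is finite-dimensional. It follows that
$$\bar R\simeq C^*X\otimes_{\mathbb F_p}\bar k,\qquad R'\simeq\bar R\otimes_{\bar k}\kappa\simeq C^*X\otimes_{\mathbb F_p}\kappa.$$
So $H^*R'$ is a localisation of a quotient of the Noetherian ring $H^*\bar R$. Hence $H^*R'$ is Noetherian, and so is $H^*X$. Apply Corollary 5.2 to the $p$-profinite completion of $X$.

*Step 2: $\operatorname{Spec}H^*R'\to\operatorname{Spec}H^*R$ is injective.* By Step 1, it suffices to show that every even-degree class $u\in H^*\bar R$ has a power in the image of $H^*R$. This is the familiar Bockstein argument; compare [BH].

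Model $R$ by a torsion-free dg ring. Suppose $u$ is represented by a cochain $c$ with $dc=p^rb$ and $r\ge1$. Then $b$ is a cocycle, and
$$d(c^p)=p^r\sum_{i=0}^{p-1}c^ibc^{p-1-i}.$$
Since $H^*\bar R$ is graded commutative, the sum represents $p\,u^{p-1}[b]=0$ there. It therefore equals $dw+pb'$ for some $w,b'$. So $u^p$ is represented by $c^p-p^rw$, whose coboundary is divisible by $p^{r+1}$.

As $H^*R$ is Noetherian, some $p^N$ kills all of its $p$-power torsion. By iteration, $u^{p^N}$ has a representative $c$ with $dc=p^{N+1}b$. The class of $b$ in $H^*R$ is $p$-power torsion, so $p^Nb=dw$ for some $w$. Then $c-pw$ is a cocycle lifting $u^{p^N}$.

*Step 3: descent.* The Koszul complex $K_k(\mathfrak r)$ has finite length homology, so $\Gamma_{\mathfrak r}k\in\operatorname{Loc}_k(\kappa)$. Hence
$$\Gamma_{\mathfrak p}R\simeq\Gamma_{\mathfrak p}R\otimes_k\Gamma_{\mathfrak r}k\in\operatorname{Loc}_R(\Gamma_{\mathfrak p}R\otimes_RR').$$
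The $R'$-module $\Gamma_{\mathfrak p}R\otimes_RR'$ is therefore nonzero. It is supported on primes over $\mathfrak p$, and by Step 2 there is just one such prime $\mathfrak p'$. By the local-to-global principle, the module lies in $\operatorname{Loc}_{R'}(\Gamma_{\mathfrak p'}R')$. Now apply Lemma 2.1. $\square$

**Proof of Theorem A.** Put $R=C^*(X;k)$. If $\mathfrak p$ contains no prime number, then $R_{\mathfrak p}$ is a localisation of $R\otimes\mathbb Q$. Together with Proposition 6.1, this proves the last assertion of the theorem. It also proves (1), since in that case $R\otimes\mathbb Q=0$.

In case (2) we may assume that $X$ is connected. Put $k_{\mathbb Q}=k\otimes\mathbb Q$. The finiteness hypothesis gives
$$R\otimes\mathbb Q\simeq C^*(X;\mathbb Q)\otimes_{\mathbb Q}k_{\mathbb Q}.$$
If $X$ is rationally formal, this is a formal commutative dg algebra with Noetherian cohomology. Such algebras are stratified and costratified by [BIK2, Theorem 8.1] and [BIK4, Theorem 10.3].

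If $H^*(X;\mathbb Q)$ is finite-dimensional, then $R\otimes\mathbb Q\in\operatorname{Thick}(k_{\mathbb Q})$ by Lemma 2.2(a). The augmentation $R\otimes\mathbb Q\to k_{\mathbb Q}$ is bijective on prime spectra. Applying $\Gamma_{\mathfrak p}$ gives the hypothesis of Lemma 2.1 at each prime. The ordinary ring $k_{\mathbb Q}$ is minimal at every prime, by the two results just cited. $\square$

## 7. Proof of Theorem B

All coefficients are now $\mathbb F_p$. For a map $f$ of $p$-profinite spaces, $f_*$ denotes restriction of scalars along the induced map of cochains.

For a connected $p$-profinite space $Y$ with Noetherian cohomology, put
$$\mathcal T(Y)=\operatorname{Thick}\big(\varphi_*C^*BV\ \big|\ \varphi\colon BV\to Y\text{ finite}\big)\subseteq\mathsf D(C^*Y).$$
This subcategory contains $\mathbb F_p$ and is closed under tensoring with compact modules. If $f\colon Z\to Y$ is finite and $Z$ is connected, then $f_*\mathcal T(Z)\subseteq\mathcal T(Y)$.

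Fix a connected $p$-profinite space $X$ with Noetherian cohomology. Theorem B is the case $W=0$ of the following statement.

**Theorem 7.1.** *Let $\psi\colon BW\to X$ be a map such that $Y=X_\psi$ has Noetherian cohomology. Then $C^*Y\in\mathcal T(Y)$.*

*Proof.* We use downward induction on $c=\operatorname{rk}\psi$, which is at most $\dim H^*X$. Assume the result for all maps of rank greater than $c$. Put $R=C^*Y$, $H=H^*Y$ and $\mathfrak m=H^{>0}$.

Choose a complement $C$ to $\ker\psi$ in $W$. Translation in $BW$ gives an action $a\colon BC\times Y\to Y$. Let $o\colon BC\to Y$ be the orbit map of the point $\psi$. Its composite with $Y\to X$ is the finite map $\psi|_{BC}$, so $o$ is finite.

Choose even-degree elements $x=(x_1,\dots,x_c)$ of $\mathfrak m$ such that $o^*x$ is a system of parameters for $H_C$. Since $H_C$ is Cohen–Macaulay, $o^*x$ is a regular sequence. Put $K=R/\!\!/x$. Steps 1–4 show that $K\in\mathcal T(Y)$, and Step 5 deduces that $R\in\mathcal T(Y)$.

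**Step 1. Maps of larger rank.** A map $\varphi\colon BV\to Y$ is adjoint to a map $\chi\colon B(W\times V)\to X$ extending $\psi$, and $Y_\varphi=X_\chi$. Let $\mathcal F$ be a set of representatives for the finite maps $\varphi$ with $\operatorname{rk}\chi>c$. It is a finite set by (L3).

We claim that every prime $\mathfrak p\neq\mathfrak m$ containing $x$ equals $(\varphi^*)^{-1}\mathfrak q$ for some $\varphi\in\mathcal F$ and some $\mathfrak q$ not containing $e_V$.

Choose $\varphi$ and $\mathfrak q$ by Lemma 3.1, and suppose that $\operatorname{rk}\chi\le c$. The projection $\pi\colon W\times V\to(W\times V)/\ker\chi$ is injective on $C$, because $\chi|_{BC}$ is finite. So $\pi|_C$ is an isomorphism. Put
$$s=(\pi|_C)^{-1}\circ\pi|_V\colon V\to C.$$
Then $\pi(w,v)=\pi(w+s(v),0)$. Taking adjoints gives $\varphi\simeq o\circ Bs$.

Hence $\mathfrak p$ is the preimage of a prime of $H_C$ containing $o^*x$. The only such prime is the maximal ideal, so $\mathfrak p=\mathfrak m$. This contradiction proves the claim.

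**Step 2. A tower.** For a $p$-profinite space $Z$ over $Y$, put
$$\Phi Z=\coprod_{\varphi\in\mathcal F}Z_\varphi,$$
where $Z_\varphi$ is formed relative to $Y$. This is an endofunctor of spaces over $Y$, with a natural transformation $\rho\colon\Phi\to\mathrm{id}$. By (L4), it preserves finiteness over $Y$.

Define $n$-cubes $\mathcal Y_n$ inductively: $\mathcal Y_0=Y$, and $\mathcal Y_{n+1}$ is the map of $n$-cubes $\rho\colon\Phi\mathcal Y_n\to\mathcal Y_n$. Let $F_n$ and $F'_n$ be the total fibres of the cubes of $R$-modules $C^*\mathcal Y_n$ and $C^*\Phi\mathcal Y_n$. They have finitely generated cohomology, $F_0=R$, and there are fibre sequences
$$F_{n+1}\xrightarrow{\ \xi_n\ }F_n\longrightarrow F'_n.$$

Each vertex of $\Phi\mathcal Y_n$ has the form $\Phi^jY$ with $j\ge1$. It is finite over $Y$. Its components have the form $X_{\chi'}$, where $\chi'$ extends the adjoint of a member of $\mathcal F$, so that $\operatorname{rk}\chi'>c$. The induction hypothesis gives
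$$F'_n\in\mathcal T(Y)\quad\text{for all }n.\tag{7.1}$$

**Step 3. Local vanishing.** We claim that, for every compact $R$-module $D$ and every prime $\mathfrak p\ne\mathfrak m$, the map
$$H^*(D\otimes_RK\otimes_RF_{n+1})_{\mathfrak p}\longrightarrow H^*(D\otimes_RK\otimes_RF_n)_{\mathfrak p}\tag{7.2}$$
induced by $\xi_n$ is zero.

If $\mathfrak p$ does not contain $x$, then $K_{\mathfrak p}=0$. Otherwise choose $\varphi\in\mathcal F$ and $\mathfrak q$ by Step 1, and use §4 with $Y$ in place of $X$.

Evaluation factors, naturally in $Z$, as
$$BV\times Z_\varphi\xrightarrow{\ \text{translation}\ }Z_\varphi\xrightarrow{\ \rho\ }Z.$$
So for $Z$ finite over $Y$, Proposition 4.1(c) shows that the unit $C^*Z\to C^*Z\otimes_RB_{\mathfrak b}$ factors through $C^*Z\to C^*\Phi Z$. This factorisation is natural and $R$-linear. Taking total fibres, $F_n\to F_n\otimes_RB_{\mathfrak b}$ factors through $F_n\to F'_n$. Its composite with $\xi_n$ is therefore zero.

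By faithful flatness (Proposition 4.1(b)), the map $H^*(M)_{\mathfrak p}\to H^*(M\otimes_RB_{\mathfrak b})$ is injective for every $R$-module $M$. Taking $M=D\otimes_RK\otimes_RF_n$ proves the claim.

**Step 4. The module $K$ lies in $\mathcal T(Y)$.** Put $K_n=K\otimes_RF_n$. Choose even-degree elements $f_1,\dots,f_d$ that generate $\mathfrak m$ up to radical. By Step 3, each map
$$K_{n+1}[f_i^{-1}]\to K_n[f_i^{-1}]$$
is *phantom*: its composite with every map from a compact $R$-module is zero.

A composite of two consecutive such maps is zero, by a standard argument (compare [CS]). The ring $H$ and the cohomology of the source $M$ are countable, so $M$ is a sequential colimit of compact modules. Hence there is a triangle $P\to P\to M\to\Sigma P$ in which $P$ is a sum of compact modules. The first phantom factors through $\Sigma P$, and the second kills every map from $\Sigma P$.

Write $\Gamma_{f}M$ for the fibre of $M\to M[f^{-1}]$. We have shown that $K_{n+2}\to K_n$ factors through $\Gamma_{f_i}K_n$ for all $n$ and $i$. Composing these factorisations and using naturality, the map $\xi\colon K_{2d}\to K_0=K$ factors through
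$$\Gamma_{f_d}\cdots\Gamma_{f_1}K=\Gamma_{\mathfrak m}K.$$

The cohomology of $\Gamma_{\mathfrak m}K$ has a finite filtration by shifted subquotients of the local cohomology modules $H^j_{\mathfrak m}(H^*K)$, for $0\le j\le d$. These modules are Artinian. So $H^*\Gamma_{\mathfrak m}K$ is finite-dimensional in each degree and vanishes in large degrees.

Since $H^*K_{2d}$ is bounded below, Lemma 2.2(b) shows that $\xi$ factors through an object of $\operatorname{Thick}(\mathbb F_p)\subseteq\mathcal T(Y)$. Thus $\xi$ is zero in the Verdier quotient $\mathsf D(R)/\mathcal T(Y)$. By (7.1) it is also an isomorphism there. Hence $K\in\mathcal T(Y)$.

**Step 5. Removing the Koszul construction.** Put $Q=C^*(BC\times Y)$, and consider the exact functor
$$G\colon\mathsf D(R)\to\mathsf D(R),\qquad G(M)=a_*(C^*BC\otimes_{\mathbb F_p}M).$$
We show that $G(K)$ is finite free and nonzero, and that it lies in $\mathcal T(Y)$. The first part adapts Broto and Henn's proof of Duflot's depth theorem [BrH].

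The self-equivalence $(g,y)\mapsto(g,a(-g,y))$ of $BC\times Y$ identifies
$$G(K)=a_*(Q/\!\!/\mathrm{pr}_2^*x)\quad\text{with}\quad(\mathrm{pr}_2)_*(Q/\!\!/x'),$$
where $x'$ is the pullback of $x$ along $(g,y)\mapsto a(-g,y)$. The $H$-module $H^*Q=H_C\otimes H$ is free. Modulo $\mathfrak m$, the sequence $x'$ becomes $(-1)^*o^*x$. This is a regular sequence in $H_C$ with nonzero finite-dimensional quotient.

By graded Nakayama, a map of bounded below free $H$-modules that is injective modulo $\mathfrak m$ is injective with free cokernel. Apply this to $x'_1,\dots,x'_c$ in turn. We find that $x'$ is regular and that $H^*Q/(x')$ is finite free and nonzero over $H$. Consequently,
$$R\in\operatorname{Thick}(G(K)),\qquad\text{and}\qquad H^*Q/(\mathrm{pr}_2^*x)\text{ is finite over }H\text{ via }a^*.\tag{7.3}$$

By (K1) and Step 4,
$$K\in\operatorname{Thick}(K/\!\!/x)\subseteq\operatorname{Thick}\big((\varphi_*C^*BV)/\!\!/x\ \big|\ \varphi\text{ finite}\big).$$
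It remains to show that $G$ sends each of these generators into $\mathcal T(Y)$. We have
$$G\big((\varphi_*C^*BV)/\!\!/x\big)=\gamma_*\big(C^*B(C\times V)/\!\!/\tilde x\big),$$
where $\gamma=a\circ(\mathrm{id}\times\varphi)$ and $\tilde x=1\otimes\varphi^*x$. Since $\varphi$ is finite, (7.3) shows that $H_{C\times V}/(\tilde x)$ is finite over $H$ via $\gamma^*$.

By (L2), we can write $C\times V\cong\ker\gamma\times E$, so that $\gamma$ is the projection to $BE$ followed by a finite map $\bar\gamma\colon BE\to Y$. Then $H_{C\times V}/(\tilde x)$ is finite over $H_E$. Lemma 2.3 gives a sequence $z$ in $(\tilde x)$ such that $C^*B(C\times V)/\!\!/z$ is finite free over $C^*BE$. By (K1) and (K2),
$$C^*B(C\times V)/\!\!/\tilde x\in\operatorname{Thick}\big(C^*B(C\times V)/\!\!/z\big).$$
Its image under $\gamma_*$ therefore lies in $\operatorname{Thick}(\bar\gamma_*C^*BE)\subseteq\mathcal T(Y)$.

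So $G(K)\in\mathcal T(Y)$, and (7.3) gives $R\in\mathcal T(Y)$. $\square$
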